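\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf R}
\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathsf X}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Optimal decay for $L_p$-representations]{Optimal decay of matrix coefficients for $L_p$-representations of simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

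\begin{abstract}
Let $G$ be a simple Lie group of real rank at least two and let $p\in(1,+\infty)$. We determine the best rate of decay of matrix coefficients which is valid for all isometric representations of $G$ on $L_p$-spaces. It is the minimum of the rate for unitary representations and of the rates of the natural representations on $L_p(G/Q)$, for $Q$ a proper parabolic subgroup. For $G=\mathrm{SL}_n(\R)$ and every $p$, the slowest decay occurs on the projective space or on its dual. The formula fails for $\mathrm{Sp}(n,1)$.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a noncompact connected simple linear Lie group and let $p,q\in(1,+\infty)$ be conjugate exponents. An \emph{$L_p$-representation} of $G$ is a strongly continuous representation $\pi$ by linear isometries of a complex space $L_p(X,m)$, with $X$ standard Borel and $m$ $\sigma$-finite. We put $\langle v,w\rangle=\int vw\,dm$ and write $\pi^*$ for the contragredient representation on $L_q(X,m)$. By the mean ergodic theorem, the closed convex hull of $\pi(G)v$ contains exactly one invariant vector $E_\pi v$, and $E_\pi$ is a linear projection with transpose $E_{\pi^*}$.

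Bekka \cite{Bek} showed that, for $p\ne2$, a completely irreducible $L_p$-representation is induced from a unitary character of a parabolic subgroup $Q$, and so lives on $L_p(G/Q)$. Unlike the unitary dual, this list gives no direct information on general representations: there is no decomposition into irreducible $L_p$-representations, and invariant subspaces are usually not $L_p$-spaces. We will prove that in higher rank the representations on $L_p(G/Q)$, together with the unitary ones, nevertheless govern the asymptotic behaviour of \emph{all} $L_p$-representations.

Fix an Iwasawa decomposition $G=KAN$. Let $\Sigma\supset\Sigma^+$ be the roots and positive roots of $\fa=\operatorname{Lie}A$ in $\fg$, let $\fa^+$ be the open Weyl chamber and $\mathcal W$ the Weyl group. Let $P=MAN$ and $\bar P=MA\bar N$ be the corresponding opposite minimal parabolic subgroups. If $Q$ is the standard parabolic subgroup attached to a set $F$ of simple roots, we put, as in \cite{Bek},
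$$\rho_{Q,p}=\frac1p\sum_{\alpha\in\Sigma^+\setminus\operatorname{span}F}\dim(\fg_\alpha)\,\alpha,\qquad \rho=\rho_{P,2}.$$
For a smooth vector $v$, let $\|v\|_{p,k}=\sum\|\pi(\X)v\|_p$, where $\X$ runs over the monomials of degree at most $k$ in a fixed basis of $\fg$.

\begin{definition}
For $Y\in\fa$, the \emph{$L_p$-decay rate} $\delta_p(Y)$ is the supremum of the numbers $\gamma\ge0$ for which there exist $C$ and $k$ such that
\begin{equation}\label{decay}
|\langle\pi(e^{tY})v,w\rangle-\langle E_\pi v,w\rangle|\le Ce^{-\gamma t}\|v\|_{p,k}\|w\|_{q,k}
\end{equation}
for every $L_p$-representation $\pi$, all smooth vectors $v$ of $\pi$ and $w$ of $\pi^*$, and all $t\geq0$.
\end{definition}

The function $\delta_p$ is $\mathcal W$-invariant and $\delta_p(-Y)=\delta_q(Y)$. The unitary rate $\delta_2$ is the usual quantitative form of property (T). It has been studied by Cowling \cite{Cow}, Howe \cite{How}, Li \cite{Li} and Oh \cite{Oh}, among others. For $p\neq2$, the standard tool is Riesz--Thorin interpolation (see \cite{Nev}), which leads to the rate $2\delta_2/\max\{p,q\}$. Strong property (T) \cite{Laf,LMS} gives exponential decay for more general Banach spaces, without optimal exponents. Our main theorem computes $\delta_p$.

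\begin{thmx}\label{A}
Assume that $G$ has real rank at least two and that $p\ne2$. For every $Y\in\overline{\fa^+}$,
$$\delta_p(Y)=\min\Big\{\delta_2(Y),\ \min_{Q,\sigma}\big(\rho-\sigma(\rho-\rho_{Q,p})\big)(Y)\Big\},$$
where $Q$ runs over the proper standard parabolic subgroups and $\sigma$ over $\mathcal W$.
\end{thmx}

The inner minimum is the slowest rate of decay of the natural representations on the spaces $L_p(G/Q)$.

Theorem~\ref{A} rests on an inequality for positive functions. Put $\ell_p(s)=s/p$ for $s\ge0$ and $\ell_p(s)=|s|/q$ for $s\le0$. For a proper subalgebra $\fh$ of $\fg$ containing $\fa$, let $\fh_\alpha=\fh\cap\fg_\alpha$ and
$$\kappa_{\fh,p}(Y)=\sum_{\alpha\in\Sigma}\dim(\fg_\alpha/\fh_\alpha)\,\ell_p(\alpha(Y)),\qquad \kappa_p(Y)=\min_\fh\kappa_{\fh,p}(Y).$$
Only finitely many functions occur in this minimum. For $p=2$, they are the functions $\rho_{\fg/\fh}$ of Benoist and Kobayashi \cite{BK}.

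Let $|g|=d(K,gK)$ be the displacement of $g$ in $G/K$. Fix $r_0$ large enough and $c_0>0$ so that $f(g)=c_0e^{-r_0|g|}$ is a probability density for the Haar measure $dg$. For a measure preserving action of $G$ on a $\sigma$-finite space $(X,m)$, we write $\lambda(g)v(x)=v(g^{-1}x)$ and $S=\lambda(f)$.

\begin{thmx}\label{B}
Assume that $G$ has real rank at least two. Let $Y\in\overline{\fa^+}$ and $0\le\gamma<\kappa_p(Y)$. For every sufficiently large $T$, there exists $C_T$ such that
$$\|S\lambda(e^{TY})Sv\|_p\le e^{-\gamma T}\|v\|_p+C_T\|E_\lambda v\|_p$$
for every measure preserving action of $G$ on a $\sigma$-finite space $(X,m)$ and every nonnegative $v\in L_p(X,m)$.
\end{thmx}

In two cases the unitary term of Theorem~\ref{A} drops out and the answer is completely explicit.

\begin{corx}\label{C}
\begin{itemize}
\item[(i)] If $G$ has real rank at least two, there exists $p_0$ such that $\delta_p(Y)=\min_Q\rho_{Q,p}(Y)$ for all $p\ge p_0$ and $Y\in\overline{\fa^+}$.
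\item[(ii)] Let $G=\mathrm{SL}_n(\R)$ with $n\ge3$, let $p\neq 2$ and $Y=\operatorname{diag}(y_1,\dots,y_n)$. Then
$$\delta_p(Y)=\min\{d_p(Y),d_q(Y)\},\qquad\text{where}\quad d_p(Y)=\min_{c\in\R}\sum_{i=1}^n\ell_p(y_i-c).$$
\end{itemize}
\end{corx}

For instance, if $Y=\operatorname{diag}(1,0,\dots,0,-1)$, then
$$\delta_p(Y)=\min\{1,n/p,n/q\},$$
whereas interpolation gives $\min\{2/p,2/q\}$. So the unitary rate persists, with no loss, on the whole interval $n/(n-1)\le p\le n$.

To prove Theorem~\ref{B}, we extract from a sequence of counterexamples a random measure on $G$ whose law is invariant under conjugation by $A$. We then show that it is either the Haar measure or is carried by a proper algebraic subset (Proposition~\ref{P}). This dichotomy is a relative of the high entropy theorem of Einsiedler and Katok \cite{EK}. The closest earlier result is the theorem of Fr\k{a}czyk and Lee \cite{FL} that, in higher rank, a Zariski dense discrete subgroup of $G$ with a finite Bowen--Margulis--Sullivan measure is a lattice. We give a direct proof, using the Hopf argument and Brin's holonomy group \cite{Bri} for a singular element of $A$.

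Singular elements are also the key to the Nevo--Zimmer theorem on projective factors of stationary actions \cite{NZ}. Corollary~\ref{C}(i) may be seen as a counterpart of that theorem at finite $p$; see \cite{ALSW} for the relation between entropy and $L_p$-spectral radii. Our treatment of measures up to scalars is inspired by Hochman \cite{Hoc}. The deduction of Theorem~\ref{A} from Theorem~\ref{B} is a Doeblin--Fortet argument, with a norm modelled on those of Gou\"ezel and Liverani \cite{GL}.

Section~\ref{SA} derives Theorem~\ref{A} from Theorem~\ref{B}. Theorem~\ref{B}, Proposition~\ref{P} and Corollary~\ref{C} are proved in Sections~\ref{SB}, \ref{SP} and~\ref{SC}. In Section~\ref{SE} we show that property (T) cannot replace the assumption on the rank.

\section{Proof of Theorem~\ref{A}}\label{SA}
We write $a_t=e^{tY}$. The letter $C$ denotes constants which are independent of the representation, of the vectors and of the time parameters. Two facts will be used repeatedly. The first is
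\begin{equation}\label{slow}
e^{-r_0|g|}SF\le\lambda(g)SF\le e^{r_0|g|}SF\qquad\text{for } F\ge0,\ g\in G.
\end{equation}
The second comes from a parametrix for a power of an elliptic operator on $G$. Given $l$ and a neighbourhood of $e$, there are finitely many monomials $\X_i$ and functions $\psi_i\in C^l_c(G)$, supported in this neighbourhood, such that
\begin{equation}\label{param}
v=\sum_i\pi(\psi_i)\pi(\X_i)v
\end{equation}
for every smooth vector $v$ of every representation $\pi$.

\vskip.2cm
$\bullet$ \emph{First step.} We claim that $\delta_p\le\min\{\delta_2,\kappa_p\}$ for every $p$, including $p=2$.

Given a unitary representation on a separable Hilbert space $\mathcal H$, the Gaussian construction provides a probability preserving $G$-space $X$ and an equivariant linear isometry $\xi:\mathcal H\to L_2(X)$ with $\|\xi(v)\|_r=c_r\|v\|$ for all $r<\infty$. So each smooth matrix coefficient of $\mathcal H$ is one of $L_p(X)$, with proportional Sobolev norms. Hence $\delta_p\le\delta_2$.

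The minimum defining $\kappa_p(Y)$ is attained at a maximal subalgebra $\fh$. Its normalizer $H$ has Lie algebra $\fh$. By the Borel density theorem, $G/H$ has no finite invariant measure, so the natural representation $\pi$ on $L_p(G/H)$ satisfies $E_\pi=0$. Let $\mathfrak r$ be an $A$-invariant complement of $\fh$. The map $Z\mapsto e^ZH$ from $\mathfrak r$ to $G/H$ is $A$-equivariant and is a chart on a small cube $B$ with edges parallel to weight vectors. If $v,w\ge0$ are smooth, compactly supported and positive on the closure of the image of $B$, then
$$\langle\pi(a_t)v,w\rangle\ge c\,\det(\Ad a_t|_{\mathfrak r})^{-1/p}\operatorname{vol}(B\cap\Ad(a_t)B)=c'e^{-t\kappa_{\fh,p}(Y)}$$
with $c,c'>0$. Thus $\delta_p\le\kappa_p$.

\vskip.2cm
$\bullet$ \emph{Second step.} We claim that $\min\{\delta_2(Y),\kappa_p(Y)\}$ is the right hand side of the formula in Theorem~\ref{A}.

A maximal subalgebra $\fh$ of $\fg$ is parabolic or reductive \cite[Chap.~VIII, \S10]{Bou}. If $\fh\supset\fa$ is reductive, the Killing form of $[\fh,\fh]$ puts $\fh_\alpha$ and $\fh_{-\alpha}$ in duality. Then $\kappa_{\fh,p}=\kappa_{\fh,2}\ge\delta_2$ by the first step, and $\fh$ can be ignored.

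The parabolic subalgebras $\fh\supset\fa$ are those for which $\fg/\fh$ is the sum of the root spaces indexed by a set $\sigma(\Sigma^+\setminus\operatorname{span}F)$, with $\sigma\in\mathcal W$. Let $Q$ and $\mathcal W_F\subset\mathcal W$ be attached to $F$. Since $\ell_p(s)=|s|/2-(1/2-1/p)s$, we obtain
\begin{align*}
\rho(Y)-\kappa_{\fh,p}(Y)&=\frac12\sum_{\alpha\in\Sigma^+\cap\operatorname{span}F}\dim(\fg_\alpha)|\sigma\alpha(Y)|+\sigma(\rho_{Q,2}-\rho_{Q,p})(Y)\\
&=\max_{\sigma'\in\mathcal W_F}\sigma\sigma'(\rho-\rho_{Q,p})(Y).
\end{align*}
This gives the claim.

\vskip.2cm
It remains to prove \eqref{decay} for $0\le\gamma<\min\{\delta_2(Y),\kappa_p(Y)\}$. The function $\kappa_p$ is $\mathcal W$-invariant and $\kappa_p(-Y)=\kappa_q(Y)$. By duality, we may therefore assume that $p>2$ and $Y\in\overline{\fa^+}$.

By the Banach--Lamperti theorem (see \cite[Section 2]{Bek}), there is a nonsingular action of $G$ on $X$ such that $\pi(g)$ is the product of a multiplier of modulus one and of the positive isometry
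$$\pi_0(g)v(x)=r(g^{-1},x)^{1/p}v(g^{-1}x),\qquad r(g,x)=dm(gx)/dm(x).$$
Up to a null set, $X$ is the union of an invariant set carrying no absolutely continuous invariant probability measure and of an invariant set carrying an equivalent one. We treat these two pieces separately.

\vskip.2cm
$\bullet$ \emph{Third step.} We claim that \eqref{decay} holds if $X$ has no absolutely continuous invariant probability measure.

Here $E_\pi=0$. By \eqref{param}, $|v|\le C\pi_0(f)\sum_i|\pi(\X_i)v|$, and similarly for $w$. So it suffices to bound the norm of $\pi_0(f)\pi_0(a_t)\pi_0(f)$.

The Maharam extension $g(x,s)=(gx,s/r(g,x))$ on $X\times\R_{>0}$ preserves $m\otimes ds$. It has no nonzero invariant $L_p$-function, so $E_\lambda=0$ for this action. For $v\in L_p(X)$, the function
$$v_R(x,s)=(2Rs)^{-1/p}v(x)\mathbf 1_{\{|\log s|\le R\}}$$
has the same norm as $v$. Define $w_R$ likewise, with $q$ in place of $p$. As $R\to\infty$, the coefficients $\langle\lambda(g)v_R,w_R\rangle$ converge boundedly to $\langle\pi_0(g)v,w\rangle$. Hence, by Theorem~\ref{B},
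$$\|\pi_0(f)\pi_0(a_t)\pi_0(f)\|\le\|S\lambda(a_t)S\|\le e^{-\gamma t}$$
for large $t$, as required.

\vskip.2cm
From now on $m$ is an invariant probability measure and $E_\pi v=0$. Then $|\pi(g)v|=\lambda(g)|v|$, the representation $\pi$ extends to a unitary one on $L_2(X)$, and $E_\lambda$ is the conditional expectation with respect to the invariant sets. Fix a compact neighbourhood $O$ of $e$ in $\bar N$ and an integer $l$, to be chosen in the fifth step. For a smooth vector $u$, define the essential suprema
$$\M_0u=\sup\{|\pi(\varphi)u|:\varphi\in C^l(\bar N),\ \supp\varphi\subset O,\ \|\varphi\|_{C^l}\le1\},\qquad \M u=\sup_{|g|\le1}\lambda(g)\M_0u,$$
where $\pi(\varphi)=\int_{\bar N}\varphi(\bar n)\pi(\bar n)d\bar n$. By \eqref{slow} and \eqref{param}, for every compact set $B\subset G$,
\begin{equation}\label{sob}
\sup_{g\in B}\lambda(g)|u|\le C\,S\sum_i|\pi(\X_i)u|.
\end{equation}
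In particular, $\|\M u\|_p\le C\|u\|_{p,k}$ for some $k$.

\vskip.2cm
$\bullet$ \emph{Fourth step.} We claim that, for all $t\ge0$,
\begin{equation}\label{dom}
\M(\pi(a_t)u)\le C\,S\lambda(a_t)S\M u.
\end{equation}

Choose $\chi\in C^\infty(\bar N)$ supported in $O$ with integral $1$. For $\varphi$ as in the definition of $\M_0$,
$$\pi(\varphi)\pi(a_t)=\int_{\bar N}\pi(\bar na_t)\pi(\varphi_{\bar n})\,d\bar n,\qquad\varphi_{\bar n}(\bar n_1)=\varphi(\bar na_t\bar n_1a_t^{-1})\chi(\bar n_1).$$
Conjugation by $a_t$ does not expand $\bar N$. So the $\varphi_{\bar n}$ are uniformly bounded in $C^l$, and they vanish for $\bar n$ outside a fixed compact set $O'$. Also $\M_0u\le\lambda(g)\M u$ for $|g|\le1$, whence $\M_0u\le CF$ for $F=S\M u$. Therefore
$$\M_0(\pi(a_t)u)\le C\int_{O'}\lambda(\bar na_t)F\,d\bar n.$$
For $b$ in a compact neighbourhood of $e$ in $P$, the elements $a_t^{-1}ba_t$ stay bounded, and \eqref{slow} gives $\lambda(\bar na_t)F\le C\lambda(\bar nba_t)F$. Integrating over $b$ and using that $\bar NP$ is open in $G$, we get $\M_0(\pi(a_t)u)\le CS\lambda(a_t)F$. One more application of \eqref{slow} yields \eqref{dom}.

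\vskip.2cm
$\bullet$ \emph{Fifth step.} We claim that, for $l$ and $k$ large enough,
\begin{equation}\label{weak}
\|E_\lambda\M(\pi(a_t)v)\|_p\le Ce^{-\gamma t}\|v\|_{p,k}.
\end{equation}

Consider the vectors $u=\pi(\varphi)\pi(a_t)v$, where $E_\pi v=0$ and $\varphi\in C^\infty(\bar N)$ is supported in a fixed cube, in exponential coordinates, whose interior contains $O$. Call $\theta\geq0$ \emph{good} if there exist $C$ and $j$ such that we always have
$$\|u\|_2\le Ce^{-\theta t}\|\varphi\|_{C^j}\|v\|_{2,j}.$$
Clearly $0$ is good. If $\theta$ is good, each norm $\|u\|_{2,k}$ satisfies the same bound with a larger $j$. Indeed, to compute $\pi(Z)u$ for $Z\in\fg$, decompose $\Ad(\bar n^{-1})Z$ along $\operatorname{Lie}\bar N\oplus\operatorname{Lie}P$. The first component is integrated by parts against $\varphi$. The second is moved past $\pi(a_t)$, at no cost because $\Ad(a_t^{-1})$ is bounded on $\operatorname{Lie}P$.

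Fix $\gamma_2$ with $\gamma<\gamma_2<\delta_2(Y)$. The unitary estimate gives
$$\|u\|_2^2=(\pi(a_t)v,\pi(\varphi)^*u)_{L_2}\le Ce^{-\gamma_2t}\|v\|_{2,k}\|\varphi\|_\infty\|u\|_{2,k}.$$
So $(\theta+\gamma_2)/2$ is good whenever $\theta$ is. After finitely many iterations, we find that $\gamma$ is good.

Now expand the test functions defining $\M_0$ in Fourier series on the cube: $\varphi=\sum_\nu\widehat\varphi(\nu)\chi_1e_\nu$, where $\chi_1$ is a fixed smooth cutoff equal to $1$ on $O$ and $|\widehat\varphi(\nu)|\le C(1+|\nu|)^{-l}$. Applying \eqref{sob} to each $\pi(\chi_1e_\nu)\pi(a_t)v$, we obtain
$$\|\M(\pi(a_t)v)\|_2\le Ce^{-\gamma t}\|v\|_{2,j}\sum_\nu(1+|\nu|)^{j-l},$$
with $j$ independent of $l$. We choose $l>j+\dim\bar N$. The estimate applies to $\mathbf 1_\Lambda v$ for every invariant set $\Lambda$. It therefore implies the pointwise inequality
$$E_\lambda\big(\M(\pi(a_t)v)^2\big)\le Ce^{-2\gamma t}\sum_{\deg\X\le j}E_\lambda\big(|\pi(\X)v|^2\big).$$
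Since $p>2$, Jensen's inequality gives \eqref{weak}.

\vskip.2cm
$\bullet$ \emph{Sixth step.} We conclude the proof of \eqref{decay}.

Apply Theorem~\ref{B} with some $\gamma'\in(\gamma,\kappa_p(Y))$. Fix $T$ so large that $Ce^{-\gamma'T}\le\frac12e^{-\gamma T}$ for the constant $C$ of \eqref{dom}. By \eqref{dom} and \eqref{weak}, the numbers $m_i=\|\M(\pi(a_{iT})v)\|_p$ satisfy
$$m_{i+1}\le\tfrac12e^{-\gamma T}m_i+C'_Te^{-\gamma iT}\|v\|_{p,k}.$$
Hence $m_i\le C''_Te^{-\gamma iT}\|v\|_{p,k}$ for all $i\ge0$.

If $\psi\in C^l_c(G)$ is supported near $e$, integration in the coordinates $P\times\bar N$ shows that $\|\pi(\psi)u\|_p\le C\|\M_0u\|_p$. So \eqref{param}, applied to $w$, gives
$$|\langle u,w\rangle|\le C\|\M u\|_p\|w\|_{q,k}$$
for $k$ large enough. This proves \eqref{decay} for $t=iT$. Replacing $v$ by $\pi(a_s)v$ with $0\le s<T$ gives it for all $t$. \qed

\section{Proof of Theorem~\ref{B}}\label{SB}
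We first describe the space in which limits will be taken. Let $\Omega$ be the set of Radon measures $\mu$ on $G$ with $\int f\,d\mu=1$. It is a Polish space for the weak convergence of the probability measures $f\mu$, and it contains $dg$. For $h\in G$ and $b\in A$, let $h\cdot\mu$ and $\tau_b\mu$ be the normalized images of $\mu$ under $g\mapsto gh^{-1}$ and $g\mapsto bgb^{-1}$. These are jointly continuous actions, and
\begin{equation}\label{comm}
\tau_b(h\cdot\mu)=(bhb^{-1})\cdot\tau_b\mu.
\end{equation}

The map $\varpi(g)=(\bar Pg,Pg)$ is a principal $MA$-bundle over an open subset of $\bar P\backslash G\times P\backslash G$. A \emph{box} is a set
$$\{z\,s(\xi,\eta):z\in O^0,\ \xi\in O^+,\ \eta\in O^-\},$$
where $O^0\subset MA$, $O^+\subset\bar P\backslash G$ and $O^-\subset P\backslash G$ are relatively compact open sets, not necessarily connected, and $s$ is a smooth section of $\varpi$ defined near $\overline{O^+}\times\overline{O^-}$. We say that $\mu$ is of \emph{product type} if, on every box, it is equivalent to a measure $dz\otimes\nu^+\otimes\nu^-$, where $dz$ is the Haar measure of $MA$. This property is $G$-invariant.

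Regard $N$ and $\bar N$ as open subsets of $\bar P\backslash G$ and $P\backslash G$. We fix a box $\B$ containing $e$ for which $O^+$ and $O^-$ are small neighbourhoods of $e$ in $N$ and $\bar N$. For integers $R\ge1$, put
$$\B_R^+=\B\cap a_R^{-1}\B a_R,\qquad\B_R^-=\B\cap a_R\B a_R^{-1},\qquad J_R(\mu)=-\frac1p\log\mu(\B^+_R)-\frac1q\log\mu(\B_R^-).$$
The next result is proved in Section~\ref{SP}.

\begin{proposition}\label{P}
Assume that $G$ has real rank at least two and let $Y\in\fa^+$. Let $\PP$ and $\PP'$ be Borel probability measures on $\Omega$ such that:
\begin{itemize}
\item[(a)] for every bounded Borel function $F$ on $\Omega\times G$,
$$\iint F(g\cdot\mu,g)f(g)\,d\mu(g)\,d\PP'(\mu)=\iint F(\mu,g)f(g)\,dg\,d\PP(\mu);$$
\item[(b)] $\PP$ is invariant under $\tau_b$ for all $b\in A$;
\item[(c)] $\PP$ and $\PP'$ are carried by measures of product type.
\end{itemize}
Then, for $\PP$-almost every $\mu$, either $\mu=dg$ or
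\begin{equation}\label{dim}
\limsup_{R\to\infty}J_R(\mu)/R\le2\rho(Y)-\kappa_p(Y).
\end{equation}
\end{proposition}

We turn to Theorem~\ref{B}. By \eqref{slow}, $S\lambda(e^{TY})Sv\le e^{r_0T\|Y-Y'\|}S\lambda(e^{TY'})Sv$. As $\kappa_p$ is continuous, we may assume that $Y\in\fa^+$.

Suppose that the theorem fails. Then for every $j$ there are $T\ge j$, a space $(X,m)$ and a unit vector $v_0\ge0$ in $L_p(X)$ with
\begin{equation}\label{contra}
c:=\|S\lambda(a_T)Sv_0\|_p>e^{-\gamma T}+j\|E_\lambda v_0\|_p.
\end{equation}
Most objects below depend on $j$, but the constants, including those implicit in $\asymp$ and $O(\cdot)$, do not.

Choose a unit vector $w_0\geq0$ in $L_q(X)$ such that $c=\langle\lambda(a_T)v,w\rangle$ for $v=Sv_0$ and $w=Sw_0$. We restrict $X$ to the invariant set on which $v$ and $w$ are positive and finite. For $Z\in\fa$, put
$$V_Z(x)=v(e^{-Z}x),\qquad W_Z(x)=w(e^{TY-Z}x),\qquad D_Z=V_ZW_Z/c.$$
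Then $D_Z=\lambda(e^Z)D_0$ is a probability density. Let $\Pi$ be the convex set of all $Z$ such that $Z$ and $TY-Z$ lie in $\overline{\fa^+}$. By \eqref{slow}, uniformly for $Z\in\Pi$ and $x\in X$,
\begin{equation}\label{leaf}
V_Z(bx)\asymp V_Z(x),\qquad W_Z(\bar bx)\asymp W_Z(x)
\end{equation}
for $b$ and $\bar b$ in given compact subsets of $P$ and $\bar P$. With $O^\pm$ as in the definition of $\B$, set
\begin{gather*}
\Phi_Z(x)=\int_{O^+}W_Z(nx)\,dn,\qquad\Psi_Z(x)=\int_{O^-}V_Z(\bar nx)\,d\bar n,\\
h^+(Z)=\int D_Z\log\frac{W_Z}{\Phi_Z}\,dm,\qquad h^-(Z)=\int D_Z\log\frac{V_Z}{\Psi_Z}\,dm.
\end{gather*}
By \eqref{slow}, these numbers are finite, and $h^+(TY)$ and $h^-(0)$ are $O(1)$.

\vskip.2cm
$\bullet$ \emph{First step.} We claim that
\begin{equation}\label{holder}
\frac1ph^+(0)+\frac1qh^-(TY)\le\gamma T+C.
\end{equation}

Let $F^+=W_0/\Phi_0$ and $F^-(x)=(V_{TY}/\Psi_{TY})(a_Tx)$. Lemma~\ref{L} below and \eqref{slow} give
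$$\int V_0^pF^+dm\le C,\qquad\int W_0^qF^-dm=\int w^q\frac{V_{TY}}{\Psi_{TY}}\,dm\le C.$$
By H\"older's inequality, $c\int D_0(F^+)^{1/p}(F^-)^{1/q}dm\le C$. Jensen's inequality and \eqref{contra} now imply \eqref{holder}.

\vskip.2cm
$\bullet$ \emph{Second step.} We claim that
\begin{equation}\label{lip}
|h^\pm(Z_1)-h^\pm(Z_2)|\le C(1+\|Z_1-Z_2\|)\qquad\text{for } Z_1,Z_2\in\Pi.
\end{equation}

The changes of variables $x\mapsto e^{\pm Z'}x$ show that
\begin{equation}\label{incr}
\begin{aligned}
h^+(Z)-h^+(Z+Z')&=2\rho(Z')+\int D_Z\log\frac{\int_{e^{-Z'}O^+e^{Z'}}W_Z(nx)\,dn}{\Phi_Z(x)}\,dm,\\
h^-(Z)-h^-(Z-Z')&=2\rho(Z')+\int D_Z\log\frac{\int_{e^{Z'}O^-e^{-Z'}}V_Z(\bar nx)\,d\bar n}{\Psi_Z(x)}\,dm.
\end{aligned}
\end{equation}
For relatively compact neighbourhoods $O,O'$ of $e$ in $N$, Lemma~\ref{L} gives
$$\int D_Z(x)\frac{\int_{O'}D_Z(nx)\,dn}{\int_OD_Z(nx)\,dn}\,dm\le C(O,O').$$
When $Z\in\Pi$, \eqref{leaf} allows us to replace $D_Z$ by $W_Z$ inside the fraction. By Jensen's inequality, the first line of \eqref{incr} is then bounded above and below for $\|Z'\|\le1$. The second line is treated in the same way. Since $\Pi$ is convex, \eqref{lip} follows.

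\vskip.2cm
For $Z\in\Pi$ and $x$ in the invariant conull set where $SD_Z$ is finite, define $\mu_{Z,x}\in\Omega$ by
$$d\mu_{Z,x}(g)=\frac{D_Z(gx)}{SD_Z(x)}\,dg.$$
Then $\mu_{Z,hx}=h\cdot\mu_{Z,x}$ and $\mu_{Z+Z',e^{Z'}x}=\tau_{e^{Z'}}\mu_{Z,x}$. Consider the cylinder
$$\mathcal C=\{tY+Z':T^{2/3}\le t\le T-T^{2/3},\ Z'\perp Y,\ \|Z'\|\le T^{1/2}\}.$$
Since $Y$ is regular, the $T^{1/2}$-neighbourhood of $\mathcal C$ lies in $\Pi$ for large $j$. Choose $Z$ uniformly at random in $\mathcal C$. Let $\PP_j$ be the law of $\mu_{Z,x}$ when $x$ has law $D_Z\,m$, and let $\PP_j'$ be its law when $x$ has law $(SD_Z)\,m$.

\vskip.2cm
$\bullet$ \emph{Third step.} We claim that, along a subsequence, $(\PP_j,\PP_j')$ converges weakly to a pair $(\PP,\PP')$ satisfying (a), (b) and (c).

The pair $(\PP_j,\PP'_j)$ satisfies (a), by the invariance of $m$. In particular, the mean of $f\mu$ under $\PP_j'$ is $f\,dg$. So $(\PP_j')$ is tight, and we may assume that it converges. For bounded continuous $F$, the inner integral on the left of (a) is a bounded continuous function of $\mu$. Hence $(\PP_j)$ converges as well, and (a) holds in the limit. Condition (b) holds because the cylinders form a F\o lner sequence in $\fa$.

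On any box, \eqref{leaf} gives
\begin{equation}\label{prod}
cD_Z(z\,s(\xi,\eta)x)\asymp W_Z(s(\xi,\eta_0)x)\,V_Z(s(\xi_0,\eta)x),
\end{equation}
where $(\xi_0,\eta_0)$ is a base point and the constants depend only on the box. So on this box each $\mu_{Z,x}$ lies between two fixed multiples of a product measure $dz\otimes\nu^+\otimes\nu^-$. This property passes to limits in $\Omega$, by weak compactness of the measures of bounded mass on the closures of the factors. Thus the closure of the set of all $\mu_{Z,x}$, for all $j$, consists of measures of product type, and (c) holds.

\vskip.2cm
$\bullet$ \emph{Fourth step.} We claim that $\PP(\{dg\})>0$.

For $g\in\B_R^+$, the first coordinate of $\varpi(g)$ lies in $a_R^{-1}O^+a_R$. We apply \eqref{prod} to the box $\B$ and use that $\mu(\B)$ is bounded on $\Omega$. This gives
$$\frac{\int_{a_R^{-1}O^+a_R}W_Z(nx)\,dn}{\Phi_Z(x)}\ge\frac1C\,\frac{\mu_{Z,x}(\B_R^+)}{\mu_{Z,x}(\B)}\ge\frac1{C'}\,\mu_{Z,x}(\B^+_R),$$
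and likewise for $\bar N$. By \eqref{incr}, with $C$ independent of $R$,
$$\frac{h^+(Z)-h^+(Z+RY)}p+\frac{h^-(Z)-h^-(Z-RY)}q\ge2\rho(Y)R-C-\int J_R(\mu_{Z,x})D_Z\,dm.$$
Fix $R$ and average over $Z\in\mathcal C$. The left hand side telescopes along each line parallel to $Y$, and the ends of $\mathcal C$ are at distance $O(T^{2/3})$ from $0$ and $TY$. By \eqref{lip}, the average is therefore $\frac RT\big(\frac1ph^+(0)+\frac1qh^-(TY)\big)+o(1)$ as $j\to\infty$. Using \eqref{holder}, we obtain
\begin{equation}\label{entropy}
\liminf_j\int J_R\,d\PP_j\ge(2\rho(Y)-\gamma)R-C.
\end{equation}

The set $\B_R^+\cap\B_R^-$ contains the square $U_R$ of a compact symmetric neighbourhood of $e$ of volume at least $e^{-CR}$. Lemma~\ref{L}, applied to $G$ with $F_1=D_Z$ and $F_2=SD_Z$, shows that
$$\int\mu(U_R)^{-1}d\PP_j(\mu)\le e^{C_1R}.$$
The same bound holds for $\PP$, since the integrand is lower semicontinuous. Now $J_R$ is upper semicontinuous, bounded below, and $e^{J_R(\mu)}\le\mu(U_R)^{-1}$. So $J_R$ is uniformly integrable for the $\PP_j$, and \eqref{entropy} gives
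$$\int J_R\,d\PP\ge(2\rho(Y)-\gamma)R-C.$$
Moreover, $\int\max\{J_R-C_1R,0\}\,d\PP\le1$. By Fatou's lemma,
$$\int\limsup_R\frac{J_R}R\,d\PP\ge2\rho(Y)-\gamma>2\rho(Y)-\kappa_p(Y).$$
The claim now follows from Proposition~\ref{P}.

\vskip.2cm
$\bullet$ \emph{Fifth step.} We claim that $c\le C\|E_\lambda v_0\|_p$ for large $j$. This contradicts \eqref{contra}.

As $dg$ is a fixed point of $G$, (a) gives $\varepsilon:=\PP'(\{dg\})=\PP(\{dg\})>0$. Fix a metric on $\Omega$ and let $\chi(\mu)=\max\{0,1-i\operatorname{dist}(\mu,dg)\}$, for a large integer $i$. Put
$$\zeta_Z(x)=\chi(\mu_{Z,x})\,SD_Z(x)^{1/2}.$$
The average of $\|\zeta_Z\|_2^2$ over $\mathcal C$ is $\int\chi^2d\PP_j'$, whose limit is at least $\varepsilon$.

Since $G$ has property (T), there is a compact symmetric set $\mathcal K\subset G$ such that $\|\zeta-E_\lambda\zeta\|_2\le C\sup_{h\in\mathcal K}\|\lambda(h)\zeta-\zeta\|_2$ for all $\zeta\in L_2(X)$. So the average of $\|\zeta_Z-E_\lambda\zeta_Z\|_2^2$ is at most $C\int\Theta_i\,d\PP_j'$, where
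$$\Theta_i(\mu)=\sup_{h\in\mathcal K}\Big|\chi(h\cdot\mu)\Big(\int f(gh^{-1})\,d\mu(g)\Big)^{1/2}-\chi(\mu)\Big|^2.$$
The functions $\Theta_i$ are continuous and uniformly bounded. They vanish at $dg$. They also tend to $0$ at every $\mu\ne dg$ as $i\to\infty$, because $\mathcal K\cdot\mu$ is a compact set not containing $dg$.

Hence we can fix $i$ such that, for all large $j$, some $Z\in\mathcal C$ satisfies $\|E_\lambda\zeta_Z\|_2^2\ge\varepsilon/2$. We can also require that $\mu(\B)$ be bounded away from $0$ on the support of $\chi$. Then, by \eqref{prod},
$$\zeta_Z(x)^2\le C\int_\B D_Z(gx)\,dg\le\frac{C'}c\,\Psi_Z(x)\Phi_Z(x).$$
Let $\zeta\ge0$ be the invariant unit vector of $L_2(X)$ proportional to $E_\lambda\zeta_Z$. The Cauchy--Schwarz inequality gives
$$\frac\varepsilon2\le\langle\zeta_Z,\zeta\rangle^2\le\frac{C'}c\int\Psi_Z\,\zeta^{2/q}dm\int\Phi_Z\,\zeta^{2/p}dm.$$
The functions $\zeta^{2/q}$ and $\zeta^{2/p}$ are invariant unit vectors of $L_q$ and $L_p$. So the first integral is at most $C\|E_\lambda v_0\|_p$ and the second is at most $C$. This proves the claim, and Theorem~\ref{B}. \qed

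\vskip.2cm
We still owe the elementary inequality used in the first, second and fourth steps.

\begin{lemma}\label{L}
Let $U$ be one of the groups $N,\bar N,G$. Let $O$ be a relatively compact neighbourhood of $e$ in $U$, and $O_1$ a compact symmetric one with $O_1^2\subset O$. If $F_1>0$ and $F_2\geq0$ are Borel functions on $X$ which are continuous along orbits, then
$$\int\frac{F_1(x)F_2(x)}{\int_OF_1(ux)\,du}\,dm(x)\le\frac1{\operatorname{vol}O_1}\int\sup_{u\in O_1}F_2(ux)\,dm(x).$$
\end{lemma}
\begin{proof}
Replace $x$ by $u_1x$ on the left and average over $u_1\in O_1$. As $U$ is unimodular and $Ou_1\supset O_1$, the denominator is then at least $\int_{O_1}F_1(ux)\,du$.
\end{proof}

\section{Proof of Proposition~\ref{P}}\label{SP}
Condition (a) has the following consequence, for every Borel set $\Lambda\subset\Omega$:
\begin{equation}\label{transfer}
\PP(\Lambda)=1\iff g\cdot\mu\in\Lambda\ \text{ for $\PP'$-almost every $\mu$ and $\mu$-almost every $g$.}
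\end{equation}
In particular, $e\in\supp\mu$ for $\PP$-almost every $\mu$.

Let $\mathcal Z_\mu$ be the Zariski closure of $\supp\mu$ in $G$, and let $H_\mu=\{h\in G:\mathcal Z_\mu h=\mathcal Z_\mu\}$. This is a Zariski closed subgroup, and $H_{g\cdot\mu}=gH_\mu g^{-1}$. The set $\Omega_1=\{\mu:\mathcal Z_\mu=G\}$ is invariant under $G$ and $\tau_A$. For $\mu\notin\Omega_1$, we have $H_\mu\ne G$.

\vskip.2cm
$\bullet$ \emph{First step.} We claim that $A\subset H_\mu$ for $\PP$-almost every $\mu$.

The polynomial functions of degree at most $d$ on $G$ which vanish on $\supp\mu$ form a point of a Grassmannian, depending measurably on $\mu$. By (b), its law is invariant under conjugation by $A$. Each $b\in A$ acts on these polynomials by a diagonalizable map with positive eigenvalues, so all its orbits in the Grassmannian converge. By Poincar\'e recurrence, our point is almost surely fixed by $A$. Thus $\mathcal Z_\mu$ is invariant under conjugation by $A$. By (c), $\supp\mu$ is invariant under left translation by $A$. The claim follows.

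\vskip.2cm
$\bullet$ \emph{Second step.} We claim that \eqref{dim} holds for $\PP$-almost every $\mu\notin\Omega_1$.

By the first step and \eqref{transfer}, $\PP'$-almost every $\mu\notin\Omega_1$ is carried by the set of $g$ with $g^{-1}Ag\subset H_\mu$. The maximal $\R$-split tori of a real algebraic group are conjugate under its real points \cite[8.2]{BT}. So the subgroups $g^{-1}Ag$ contained in $H_\mu$ fall into finitely many $H_\mu$-conjugacy classes. As $MA$ has finite index in the normalizer of $A$, the measure $\mu$ is carried by finitely many sets $MHg_0$, where $H=g_0H_\mu g_0^{-1}$ is a proper closed subgroup containing $A$.

Fix one of these sets and a compact subset $\mathcal K$ of $H$. Let $\fh=\operatorname{Lie}H$ and $e^\pm=\sum_{\alpha\in\Sigma^+}\dim(\fh_{\pm\alpha})\alpha(Y)$. Choose a symmetric neighbourhood $\mathcal V$ of $e$, invariant under conjugation by $M$, with $\mathcal V^6\subset\B$. Put $\mathcal V_R=\mathcal V\cap a_R^{-1}\mathcal Va_R$.

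In exponential coordinates, we see that $\mathcal V_R\cap H$ has Haar measure at least $C^{-1}\exp(-Re^+)$ in $H$. A maximal packing then shows that $\mathcal K$ is covered by $C\exp(Re^+)$ right translates of $\mathcal V_R^2$. Since $\mathcal V\cap M\subset\mathcal V_R$, the set $M\mathcal Kg_0$ is covered by $C\exp(Re^+)$ right translates of $\mathcal V_R^3$. A translate containing $g$ is contained in $\B_R^+g$. Therefore
$$\mu\{g\in M\mathcal Kg_0:\mu(\B_R^+g)<R^{-2}\exp(-Re^+)\}\le CR^{-2}.$$
The same holds for $\B_R^-$ and $e^-$. By the Borel--Cantelli lemma, for $\mu$-almost every $g\in M\mathcal Kg_0$,
$$\limsup_R\frac{J_R(g\cdot\mu)}R\le\frac{e^+}p+\frac{e^-}q=2\rho(Y)-\kappa_{\fh,p}(Y).$$
The claim follows from \eqref{transfer}.

\vskip.2cm
$\bullet$ \emph{Third step.} Let $N_\mu=N\cap\supp\mu$ and $\bar N_\mu=\bar N\cap\supp\mu$. We claim that, for $\PP$-almost every $\mu\in\Omega_1$, every neighbourhood of $(e,e)$ in $N_\mu\times\bar N_\mu$ is Zariski dense in $N\times\bar N$.

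Suppose that $\supp\mu$ contains $e$ and a point $g\in\bar Pn\cap P\bar n$, with $n\in N$ and $\bar n\in\bar N$. The images of $e,n,\bar n,g$ under $\varpi$ form the product set $\{\bar P,\bar Pn\}\times\{P,P\bar n\}$. So these four points lie in a common box, and (c) gives $n\in N_\mu$. Now $\bar PN\cap P\bar N$ is Zariski open in $G$, and $g\mapsto n$ is a dominant rational map. Hence $N_\mu$ is Zariski dense in $N$ for almost every $\mu\in\Omega_1$.

Let $r_d(\mu)$ be the infimum of the $r>0$ such that no nonzero polynomial of degree at most $d$ on $\operatorname{Lie}N$ vanishes on $\{Z:\|Z\|\le r,\ e^Z\in N_\mu\}$. We have just seen that $r_d$ is almost surely finite on $\Omega_1$. For $b=a_1^{-1}$, we have $r_d(\tau_b\mu)\le\theta\, r_d(\mu)$ with a constant $\theta<1$. By (b), $r_d=0$ almost surely on $\Omega_1$. The same argument applies to $\bar N$, and the claim is proved.

\vskip.2cm
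$\bullet$ \emph{Fourth step.} We claim that $\PP|_{\Omega_1}$ is $G$-invariant.

Fix a simple root $\alpha$. Since the rank is at least two, there is a nonzero $Z_0\in\overline{\fa^+}$ with $\alpha(Z_0)=0$. Let $b=e^{Z_0}$, and let $L$ be the centralizer of $Z_0$. Write $\fg=\bar\fu\oplus\fl\oplus\fu$ according to the sign of the eigenvalues of $\operatorname{ad}Z_0$, and put $U=\exp\fu\subset N$ and $\bar U=\exp\bar\fu\subset\bar N$.

Let $\beta^\pm(\mu)$ be the weak limit of the probability measures $\frac1k\sum_{i<k}\delta_{\tau_b^{\pm i}\mu}$ on $\Omega$, when it exists. By \eqref{comm} and the continuity of the action,
\begin{equation}\label{hopf}
\beta^+(\bar ul\cdot\mu)=l_*\beta^+(\mu),\qquad\beta^-(ul\cdot\mu)=l_*\beta^-(\mu)\qquad(l\in L,\ u\in U,\ \bar u\in\bar U).
\end{equation}
Let $\Lambda$ be the set where both limits exist and are equal, and call $\beta(\mu)$ their common value. The set $\Lambda$ is $L$-invariant. By Birkhoff's theorem, $\PP(\Lambda)=1$ and
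\begin{equation}\label{bary}
\PP|_{\Omega_1}=\int_{\Omega_1}\beta(\mu)\,d\PP(\mu).
\end{equation}

Take a $\PP'$-typical $\mu\in\Omega_1$. By \eqref{transfer}, the set $\{g:g\cdot\mu\in\Lambda\}$ is $\mu$-conull. It is left $MA$-invariant, so on each box it is the preimage under $\varpi$ of a $\nu^+\otimes\nu^-$-conull set of pairs. By Fubini's theorem, for almost every $(\xi_0,\eta_0)$ and then almost every $(\xi,\eta)$, this set contains all four pairs in $\{\xi_0,\xi\}\times\{\eta_0,\eta\}$.

Let $g_0$ be $\mu$-typical, put $\mu_0=g_0\cdot\mu$, and write $(\xi_0,\eta_0)=\varpi(g_0)$ and $(\xi,\eta)=(\bar Png_0,P\bar ng_0)$. We obtain a set $\mathcal D$, dense in a small neighbourhood of $(e,e)$ in $N_{\mu_0}\times\bar N_{\mu_0}$, such that
$$\mu_0,\ n\cdot\mu_0,\ \bar n\cdot\mu_0,\ g\cdot\mu_0\in\Lambda\qquad\text{for }(n,\bar n)\in\mathcal D,\ g\in\bar Pn\cap P\bar n.$$
By the third step and \eqref{transfer}, the intersection of $\mathcal D$ with any neighbourhood of $(e,e)$ is Zariski dense in $N\times\bar N$.

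For $(n,\bar n)$ near $(e,e)$, define $u\in U$ and $\bar u\in\bar U$ by $n\in Lu$ and $\bar n\in L\bar u$, and decompose
$$u\bar u^{-1}=\bar u_1\,l\,u_1\in\bar ULU.$$
Then $l=l(n,\bar n)$ is a rational map, regular and equal to $e$ at $(e,e)$. The element $g_1=\bar u_1^{-1}u=lu_1\bar u$ satisfies
$$Lg_1=L\bar Uu\cap LU\bar u\supset\bar Pn\cap P\bar n.$$
So, for $(n,\bar n)\in\mathcal D$, the measures $u\cdot\mu_0$, $\bar u\cdot\mu_0$ and $g_1\cdot\mu_0$ belong to $\Lambda$. By \eqref{hopf}, $\beta(u\cdot\mu_0)=\beta(\bar u\cdot\mu_0)=\beta(\mu_0)$, and then
$$\beta(\mu_0)=\beta^+(\bar u_1^{-1}u\cdot\mu_0)=\beta^-(lu_1\bar u\cdot\mu_0)=l_*\beta(\mu_0).$$
Thus $l(\mathcal D)$ is contained in the stabilizer $\Gamma$ of $\beta(\mu_0)$ in $L$. This is a closed subgroup; let $\mathfrak s$ be its Lie algebra and $\Gamma^0$ its identity component.

Let $\Gamma'$ be any Zariski closed subgroup of $L$ containing $\Gamma^0$. We show that $\operatorname{Lie}\Gamma'=\fl$. As $\Gamma^0$ is open in $\Gamma$, we have $l(n,\bar n)\in\Gamma'$ for all $(n,\bar n)\in\mathcal D$ near $(e,e)$. By Zariski density, this holds for all $(n,\bar n)$ near $(e,e)$. For $Z\in\fu$ and $Z'\in\bar\fu$, the coefficient of $st$ in $\log l(e^{sZ},e^{tZ'})$ is the $\fl$-component of $-[Z,Z']$. So all these components lie in $\operatorname{Lie}\Gamma'$. An element of $\fl$ which is orthogonal to them for the Killing form centralizes $\fu$ and $\bar\fu$. The elements of $\fl$ centralizing $\fu$ and $\bar\fu$ form an ideal of $\fg$, which is zero because $\fg$ is simple and $\fl\neq\fg$. Hence $\operatorname{Lie}\Gamma'=\fl$.

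Taking for $\Gamma'$ the normalizer of $\mathfrak s$, we see that $\mathfrak s$ is an ideal of $\fl$. Taking next the subgroup of this normalizer which acts trivially on $\fl/\mathfrak s$, we get $\mathfrak s\supset[\fl,\fl]\supset\fg_\alpha\oplus\fg_{-\alpha}$.

By \eqref{transfer}, $\beta(\mu)$ is therefore invariant under $\exp\fg_{\pm\alpha}$ for $\PP$-almost every $\mu\in\Omega_1$. By \eqref{bary}, so is $\PP|_{\Omega_1}$. As $\alpha$ runs over the simple roots, these sets generate $G$.

\vskip.2cm
$\bullet$ \emph{Fifth step.} We claim that $\mu=dg$ for $\PP$-almost every $\mu\in\Omega_1$.

Apply (a) to $F(\mu,g)=F_1(g^{-1}\cdot\mu)F_2(g)$, where $F_1$ vanishes outside $\Omega_1$. By the fourth step,
$$\int F_1(\mu)\Big(\int F_2f\,d\mu\Big)d\PP'(\mu)=\int F_1\,d\PP\,\int F_2f\,dg.$$
Taking $F_2=1$ shows that $\PP=\PP'$ on $\Omega_1$. Letting $F_2$ run over a countable dense subset of $C_c(G)$ then gives the claim. Together with the second step, this proves Proposition~\ref{P}. \qed

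\section{Proof of Corollary~\ref{C}}\label{SC}
We use the bounds of Oh \cite[Theorem 1.1]{Oh} for unitary representations. They are stated for $K$-finite vectors, and pass to smooth vectors by expansion in $K$-types. They give $\delta_2(Y)\ge c\|Y\|$, for some $c>0$, whenever $G$ has real rank at least two. For $\mathrm{SL}_n(\R)$ and $y_1\ge\dots\ge y_n$, they give
\begin{equation}\label{oh}
\delta_2(Y)\ge\frac12\sum_{i\le n/2}(y_i-y_{n+1-i})=d_2(Y).
\end{equation}

(i) For $p$ large, each $\rho-\rho_{Q,p}$ is dominant, so the minimum over $\sigma$ in Theorem~\ref{A} is attained at $\sigma=1$. Moreover, $\rho_{Q,p}(Y)\le c\|Y\|\le\delta_2(Y)$ for $p$ large.

(ii) We may assume that $Y$ is dominant and, by duality, that $p\geq q$. Since $\ell_2=(\ell_p+\ell_q)/2$, \eqref{oh} implies $\delta_2\ge\min\{d_p,d_q\}$. By Theorem~\ref{A} and the second step of its proof, it suffices to show that $\min\{d_p,d_q\}$ is the minimum of $\kappa_{\fh,p}$ over the maximal parabolic subalgebras $\fh\supset\fa$.

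These subalgebras correspond to the nonempty proper subsets $I$ of $\{1,\dots,n\}$, with
$$\kappa_{\fh,p}(Y)=\sum_{i\in I,\,j\notin I}\ell_p(y_i-y_j).$$
The minima defining $d_p$ and $d_q$ are attained at one of the $y_i$. So $d_p(Y)$ and $d_q(Y)$ occur for sets with $|I|=n-1$ and $|I|=1$ respectively.

Now let $I$ be arbitrary, and put $r=|I|$, $r'=n-r$. For $s\in\R$, let $a$ and $b$ be the numbers of indices $i$, inside and outside $I$, with $y_i>s$. Put $a'=r-a$, $b'=r'-b$, $k=a+b$, $k'=n-k$ and $u=p/q\ge1$. Then
$$p\kappa_{\fh,p}=\int(ab'+ua'b)\,ds,\qquad pd_p=\int\min\{k,uk'\}\,ds,\qquad pd_q=\int\min\{uk,k'\}\,ds.$$
With $\theta=(r'-1)/(n-2)\in[0,1]$, it is therefore enough to check that, for $1\le k\le n-1$,
$$ab'+ua'b\ge\theta\min\{uk,k'\}+(1-\theta)\min\{k,uk'\}.$$
The right hand side is at most $uk$, at most $uk'$, and at most $\theta k'+(1-\theta)k$.
\begin{itemize}
\item If $a=0$ or $b'=0$, the left hand side is at least $uk$ or $uk'$ respectively.
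\item If $b=0$, it equals $r'k$. This is at least $\theta k'+(1-\theta)k$, because equality holds at $k=1$ and the latter expression has slope at most $1$ in $k$. The case $a'=0$ is symmetric.
\item Otherwise $k,k'\ge2$, and $ab'+a'b\ge n-2\ge\max\{k,k'\}$. \qed
\end{itemize}

\section{An example: $\mathrm{Sp}(n,1)$}\label{SE}
Let $G=\mathrm{Sp}(n,1)$ with $n\ge2$, and let $Y\in\fa^+$ have norm one. This group has property (T), and $\delta_2(Y)>0$ by \cite{Cow}. For $p$ close to $1$, the formula of Theorem~\ref{A} would therefore give $\delta_p(Y)=2\rho(Y)/q$. We show that this is false.

A torsion-free cocompact lattice of $G$ is a nonelementary hyperbolic group, so it has a nontrivial normal subgroup $\Gamma_0$ of infinite index \cite{Del}. Let $X=G/\Gamma_0$ and $B_t=\{g\Gamma_0:|g|\le t\}$. Sambusetti \cite{Sam} proved that the universal cover of a closed negatively curved manifold has strictly larger exponential growth rate than every other normal cover. Hence $m(B_t)\le Ce^{\omega t}$ for some $\omega<2\rho(Y)$.

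Let $v\ge0$ be a smooth function of integral one supported in $B_1$. Let $\psi$ be a smooth probability density on $G$ supported in $\{|g|\le1\}$, and put $w_t=\lambda(\psi)\mathbf 1_{B_{t+2}}$. Then $E_\lambda=0$, since $X$ has infinite volume, while
$$\langle\lambda(a_t)v,w_t\rangle=1,\qquad\|w_t\|_{q,k}\le C_ke^{\omega t/q}.$$
Consequently $\delta_p(Y)\le\omega/q<2\rho(Y)/q$.

\begin{thebibliography}{ALSW}

\bibitem[ALSW]{ALSW} B. Anderson-Sackaney, T. de Laat, E. Samei and M. Wiersma, \emph{Entropies and Poisson boundaries of random walks on groups with rapid decay}, arXiv:2410.19689.

\bibitem[Bek]{Bek} B. Bekka, \emph{The $L_p$-dual space of a semisimple Lie group}, arXiv:2405.12919.

\bibitem[BK]{BK} Y. Benoist and T. Kobayashi, \emph{Tempered reductive homogeneous spaces}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem[BT]{BT} A. Borel and J. Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES \textbf{27} (1965).

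\bibitem[Bou]{Bou} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie, Chapitres 7 et 8}, Hermann, 1975.

\bibitem[Bri]{Bri} M. Brin, \emph{Topological transitivity of one class of dynamic systems and flows of frames on manifolds of negative curvature}, Funct. Anal. Appl. \textbf{9} (1975).

\bibitem[Cow]{Cow} M. Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. \textbf{739}, Springer, 1979.

\bibitem[Del]{Del} T. Delzant, \emph{Sous-groupes distingu\'es et quotients des groupes hyperboliques}, Duke Math. J. \textbf{83} (1996).

\bibitem[EK]{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. \textbf{56} (2003).

\bibitem[FL]{FL} M. Fr\k{a}czyk and M. Lee, \emph{Discrete subgroups with finite Bowen--Margulis--Sullivan measure in higher rank}, arXiv:2305.00610.

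\bibitem[GL]{GL} S. Gou\"ezel and C. Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems \textbf{26} (2006).

\bibitem[Hoc]{Hoc} M. Hochman, \emph{Dynamics on fractals and fractal distributions}, arXiv:1008.3731.

\bibitem[How]{How} R. Howe, \emph{On a notion of rank for unitary representations of the classical groups}, in: Harmonic analysis and group representations, Liguori, 1982.

\bibitem[LMS]{LMS} T. de Laat, M. Mimura and M. de la Salle, \emph{On strong property (T) and fixed point properties for Lie groups}, Ann. Inst. Fourier \textbf{66} (2016).

\bibitem[Laf]{Laf} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. \textbf{143} (2008).

\bibitem[Li]{Li} J.-S. Li, \emph{The minimal decay of matrix coefficients for classical groups}, in: Harmonic analysis in China, Kluwer, 1995.

\bibitem[Nev]{Nev} A. Nevo, \emph{Spectral transfer and pointwise ergodic theorems for semi-simple Kazhdan groups}, Math. Res. Lett. \textbf{5} (1998).

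\bibitem[NZ]{NZ} A. Nevo and R. J. Zimmer, \emph{A structure theorem for actions of semisimple Lie groups}, Ann. of Math. \textbf{156} (2002).

\bibitem[Oh]{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113} (2002), 133--192.

\bibitem[Sam]{Sam} A. Sambusetti, \emph{Asymptotic properties of coverings in negative curvature}, Geom. Topol. \textbf{12} (2008), 617--637.

\end{thebibliography}

\end{document}
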